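\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\numberwithin{equation}{section}

\renewcommand{\to}{\longrightarrow}
\newcommand{\defequal}{:=}
\newcommand{\reals}{{\mathbb R}}
\newcommand{\complex}{{\mathbb C}}
\newcommand{\integers}{{\mathbb Z}}
\newcommand{\rationals}{{\mathbb Q}}
\newcommand{\FG}{\overline{B}\Gamma}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[The truncated Weil algebra and holomorphic foliations]{The truncated Weil algebra and the classifying space of holomorphic foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
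The secondary characteristic classes of a holomorphic foliation with framed normal bundle come from the cohomology of a truncated Weil algebra. We prove that, in every codimension, this cohomology injects into the cohomology of Haefliger's classifying space. All of the classes, including the rigid ones, are independent on a single algebraic foliation, and each of them is detected by a homotopy group. We also show that the normal bundle map from Haefliger's classifying space to $BU(q)$ is surjective on rational homotopy groups. For smooth foliations of codimension $q$, we prove that the Pontryagin monomials are independent through degree $8q/5$, and that those in $p_1, \dots, p_j$ are independent through degree $2q-2j$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Weil algebras serve as infinitesimal models for classifying spaces. If $G$ is a compact, connected Lie group, then the basic elements of its Weil algebra form the real cohomology of $BG$ \cite{cartan}. Mehta \cite{mehta} and Arias Abad and Crainic \cite{abad-crainic} have attached a Weil algebra to every Lie algebroid, and both papers ask which part of it accounts for the cohomology of the classifying space of an integrating groupoid (see \cite{ams} for recent work in the presence of a Cartan connection). When the groupoid is not proper, an infinitesimal model cannot be expected to capture all of the cohomology. The first question is then whether the model is faithful, in the sense that the classes it produces are nonzero.

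The oldest instance of this question concerns Haefliger's groupoid $\Gamma_q$ of germs of local diffeomorphisms of $\reals^q$, or of local biholomorphisms of $\complex^q$. Let $\FG_q$ be the classifying space for $\Gamma_q$-structures with framed normal bundle \cite{haefliger}. Here the infinitesimal model is a truncation $W_q$ of the Weil algebra of $\mathfrak{gl}_q$, whose cohomology is that of the Lie algebra of formal vector fields \cite{gf} (see \cite{accornero-crainic} for a modern account). The comparison map
\begin{equation}\label{eqn:delta}
\Delta: H^\bullet(W_q) \to H^\bullet(\FG_q)
\end{equation}
of Bott and Haefliger \cite{bott:lectures, bott-haefliger} gives the secondary characteristic classes of foliations. It has been asked since the early 1970s whether $\Delta$ is injective.

Large families of classes are known to be independent. In the smooth case, we mention the work of Kamber and Tondeur \cite{kt}, Baker \cite{baker}, and Heitsch \cite{heitsch:variation}, and we refer to \cite{hurder:survey} for a survey. In the holomorphic case, Baum and Bott \cite{baum-bott} treated the classes of lowest degree by means of the residues of linear vector fields. The classes that are \emph{rigid} under deformations \cite{heitsch:rigid} are harder to reach. Hurder \cite{hurder:rigid} found independent families of rigid classes for holomorphic foliations, and his work is the closest to ours. As far as we know, the injectivity of $\Delta$ in arbitrary codimension has remained open in both categories.

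In this paper, we settle the holomorphic case. We prove that $\Delta$ is injective for every $q$, by exhibiting one algebraic foliation on which all of the classes are independent (Theorem \ref{thm:injective}). Moreover, every nonzero class of positive degree is nonzero on some homotopy class of maps from a sphere to $\FG_q$, and each Chern class $c_1, \dots, c_q$ of the normal bundle is nonzero on a homotopy group of $B\Gamma_q$ (Theorem \ref{thm:spheres}). The last statement would be automatic if $\FG_q$ were $2q$-connected. The general connectivity theorem of Landweber \cite{landweber} and Adachi \cite{adachi} gives only $q$-connectedness, and thus reaches about half of the Chern classes.

The proof combines two observations. The first is that, over the $2q$-skeleton of a foliated manifold, the secondary classes of the frame bundle are determined by the topology of the normal bundle. The use of frame bundles and of rational homotopy theory for this purpose goes back to Schweitzer and Whitman \cite{sw} and to Hurder \cite{hurder:dual, hurder:rigid}. It reduces the problem to that of finding a foliation whose normal bundle is sufficiently general through degree $2q$.

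The second observation supplies such a foliation. A general linear action of the torus $(\complex^*)^q$ on $\complex^{2q}$ has orbits of codimension $q$, and it is locally free outside of a union of subspaces of codimension $q+1$. The locally free locus is therefore $2q$-connected, so through degree $2q$ it has the equivariant cohomology of a point. Torus actions on such open sets are familiar from toric geometry \cite{cox} and from the construction of non-K\"ahler manifolds \cite{bosio, meersseman}, where one shrinks the open set so as to obtain a Hausdorff quotient. For us it is essential to keep all of it. To obtain spherical classes, we choose the action to have a cyclic symmetry.

We do not settle the smooth case, where we can offer only a partial result about the primary classes. By Bott's theorem \cite{bott:obstruction}, the Pontryagin ring of a foliation of codimension $q$ vanishes above degree $2q$. Thurston's theorem \cite{thurston} shows that there are no universal relations through degree $q+2$, and products of his examples in codimension $2$ give individual nonzero classes up to degree $2q$ (see \cite{hurder:survey}). We show that there are no universal relations through degree $8q/5$, and none among $p_1, \dots, p_j$ through degree $2q-2j$ (Theorem \ref{thm:pontryagin}).

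The sections are arranged as follows. In \S\ref{sec:weil} and \S\ref{sec:classes}, we recall the truncated Weil algebra and the definition of the secondary classes. In \S\ref{sec:skeleton}, we give a criterion for the characteristic map to have a left inverse. Section \ref{sec:construction} contains the construction of a foliation that satisfies the criterion, and the main theorems are deduced in \S\ref{sec:main}. Smooth foliations are taken up in \S\ref{sec:smooth}, which may be read on its own.

Except in \S\ref{sec:smooth}, the groupoid $\Gamma_q$ is the holomorphic one, codimension means complex codimension, and all differential forms and cohomology groups have complex coefficients. We fix $q \geq 1$.

\section{Truncated Weil algebras}\label{sec:weil}

\subsection{Differential algebras}

By a \emph{differential algebra}, we mean a nonnegatively graded, graded commutative algebra over $\complex$ with a differential of degree $1$. A graded commutative algebra is regarded as a differential algebra with zero differential.

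\begin{dfn}
A \emph{weak morphism} $A \rightsquigarrow B$ is a finite chain of morphisms of differential algebras, leading from $A$ to $B$, in which every arrow that points backward is a quasi-isomorphism.
\end{dfn}

A weak morphism induces an algebra homomorphism $H^\bullet(A) \to H^\bullet(B)$.

\begin{dfn}
Let $A$ be a differential algebra, and let $a = (a_1, \dots, a_q)$ be cocycles with $|a_i| = 2i$. The \emph{Koszul extension} of $A$ is
\[ K(A,a) \defequal A \otimes \textstyle\bigwedge(y_1, \dots, y_q), \qquad |y_i| = 2i-1, \qquad dy_i = a_i. \]
\end{dfn}

A morphism $\phi: A \to B$ induces a morphism $K(A,a) \to K(B,\phi(a))$. Filtering by the number of factors $y_i$, we see that the latter is a quasi-isomorphism if $\phi$ is.

\subsection{The algebra $W_q$}

The Weil algebra $\mathcal{W}(\mathfrak{g}) = \bigwedge \mathfrak{g}^* \otimes \mathrm{S}\,\mathfrak{g}^*$ is the double complex of the $Q$-algebroid $[-1]T\mathfrak{g}$ \cite{mehta}. In other words, it is the algebra of differential forms on $[-1]\mathfrak{g}$, the form degree being the degree in $\mathrm{S}\,\mathfrak{g}^*$. It is acyclic, but its quotient by the forms of degree greater than $q$ is not. For $\mathfrak{g} = \mathfrak{gl}_q(\complex)$, this quotient is quasi-isomorphic to a smaller algebra \cite{godbillon}, which is the one that we will use.

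Let $S \defequal \complex[c_1, \dots, c_q]$, where $|c_i| = 2i$, be the algebra of invariant polynomials on $\mathfrak{gl}_q(\complex)$. For any graded algebra $R$, we write $R_{[q]}$ for the quotient of $R$ by the elements of degree greater than $2q$.

\begin{dfn}
The \emph{truncated Weil algebra} is $W_q \defequal K(S_{[q]}, c)$.
\end{dfn}

The cohomology of $W_q$ was described by Vey. For $I = (i_1 < \dots < i_s)$ and $J = (j_1 \leq \dots \leq j_l)$, with entries between $1$ and $q$, we write $y_I c_J$ for the corresponding monomial, and we set $|J| \defequal j_1 + \dots + j_l$.

\begin{thm}[\cite{godbillon}]\label{thm:vey}
The cohomology of $W_q$ has a basis represented by $1$ and the cocycles $y_I c_J$ such that $I$ and $J$ are nonempty, $|J| \leq q < i_1 + |J|$, and $i_1 \leq j_1$.
\end{thm}

The rigid classes are those for which $i_1 + |J| > q+1$.

\begin{cor}\label{cor:vey}
The product of any two classes of positive degree in $H^\bullet(W_q)$ is zero, and there is a morphism $H^\bullet(W_q) \to W_q$ that induces the identity in cohomology.
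\end{cor}

\begin{proof}
For each of Vey's cocycles, we have $2|J| \geq i_1 + |J| > q$. Therefore the product of any two of them vanishes in $W_q$, and together with $1$ they span a subalgebra.
\end{proof}

\section{Secondary classes of holomorphic foliations}\label{sec:classes}

\subsection{Classifying spaces}

A \emph{transversely holomorphic foliation} of codimension $q$ on a manifold $M$ is defined by local submersions $(z^1, \dots, z^q)$ to $\complex^q$ that differ by biholomorphisms. Its normal bundle $N$ is a complex vector bundle of rank $q$, and a \emph{framing} is a smooth trivialization of $N$. A holomorphic foliation on a complex manifold is a special case.

Taking derivatives of germs gives a map $\nu: B\Gamma_q \to B\GL_q(\complex)$, whose homotopy fibre is $\FG_q$. A transversely holomorphic foliation has a classifying map $M \to B\Gamma_q$, and a framing lifts this map to $\FG_q$. Conversely, any map from a finite complex to $\FG_q$ becomes the classifying map of a framed foliation once the complex is replaced by a suitable manifold of the same homotopy type \cite{haefliger}.

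We will need the following result only to the extent that it makes $\FG_q$, and hence $B\Gamma_q$, simply connected.

\begin{thm}[\cite{landweber, adachi}]\label{thm:adachi}
The space $\FG_q$ is $q$-connected.
\end{thm}

\subsection{The characteristic map}

A connection $\nabla$ on $N$ is a \emph{Bott connection} if its matrix in each local frame $\{\partial/\partial z^i\}$ has entries in the $C^\infty$-span of $dz^1, \dots, dz^q$. Such connections may be constructed with a partition of unity. The curvature of a Bott connection has entries in the ideal generated by the $dz^i$, and the $(q+1)$st power of this ideal is zero. It follows that the Chern forms $c_i(\nabla)$ define a morphism $S_{[q]} \to \Omega(M)$.

Given a framing, the Chern--Simons forms of $\nabla$ are primitives for the Chern forms, so the above morphism extends to a morphism $W_q \to \Omega(M)$. The induced map
\[ \Delta_M: H^\bullet(W_q) \to H^\bullet(M) \]
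does not depend on $\nabla$, and it is the pullback of the universal map (\ref{eqn:delta}) by the classifying map \cite{bott:lectures, bott-haefliger}.

\begin{rmk}
These are the classes of the complex normal bundle $N$. One obtains further invariants by mixing them with their complex conjugates, and we make no claims about those.
\end{rmk}

\subsection{Frame bundles}

Suppose that the foliation on $M$ is not framed, and let $F \to M$ be the bundle of complex frames of $N$. The pullback foliation on $F$ has a tautological framing, and the pullback of $\nabla$ is a Bott connection for it. Sending $y_i$ to the Chern--Simons form on $F$, we may factor the characteristic map of $F$ as
\begin{equation}\label{eqn:chevalley}
W_q \to K(\Omega(M), c(\nabla)) \to \Omega(F).
\end{equation}
The Chern--Simons forms restrict on each fibre to generators of the exterior algebra $H^\bullet(\GL_q(\complex))$. By Chevalley's theorem \cite[Chapter IX]{ghv}, the second arrow in (\ref{eqn:chevalley}) is a quasi-isomorphism.

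\section{A criterion for independence}\label{sec:skeleton}

The following criterion involves only the normal bundle and the cohomology of $M$ through degree $2q$. The foliation enters only in that it makes $\Delta_F$ well-defined.

\begin{dfn}\label{dfn:universal}
A transversely holomorphic foliation of codimension $q$ on a connected manifold $M$ is \emph{large} if there exist a commutative graded algebra $R$, concentrated in even degrees, and
\begin{enumerate}
\item a morphism $w: R \to \Omega(M)$ that induces an isomorphism in cohomology in degrees $\leq 2q$,
\item elements $f_i \in R^{2i}$, $1 \leq i \leq q$, such that $w(f_i)$ represents $c_i(N)$, and
\item a homomorphism of graded algebras $r: R_{[q]} \to S_{[q]}$ such that $r(f_i) = c_i$.
\end{enumerate}
\end{dfn}

\begin{prop}\label{prop:criterion}
Let $M$ be equipped with a large foliation, and let $F$ be the frame bundle of $N$. Then
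\begin{enumerate}
\item there is a weak morphism $\Omega(M) \rightsquigarrow S_{[q]}$ that takes the class $c_i(N)$ to $c_i$ for all $i$, and
\item there is a weak morphism $\Omega(F) \rightsquigarrow W_q$ that induces a left inverse to $\Delta_F$.
\end{enumerate}
\end{prop}

\begin{proof}
We begin by truncating $\Omega(M)$. Let $A \subseteq \Omega(M)$ consist of the constants in degree $0$, a linear complement to the closed forms in degree $1$, and all forms in degrees $\geq 2$. This is a differential subalgebra. Since $M$ is connected and $H^1(M) = R^1 = 0$, the inclusion is a quasi-isomorphism. We note that $A$ contains the image of $w$.

Let $D$ be a linear complement to the closed forms in $\Omega^{2q}(M)$. Because $A^0 = \complex$, the subspace $D \oplus \Omega^{>2q}(M)$ is a differential ideal in $A$. Let $C$ be the quotient. Then $C$ vanishes in degrees greater than $2q$, and $A \to C$ induces an isomorphism in cohomology in degrees $\leq 2q$. Therefore $w$ induces a quasi-isomorphism $R_{[q]} \to C$, and the chain
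\[ \Omega(M) \longleftarrow A \to C \longleftarrow R_{[q]} \stackrel{r}{\to} S_{[q]} \]
proves the first statement.

Let $\nabla$ be a Bott connection, and choose $\eta_i \in A^{2i-1}$ such that
\[ c_i(\nabla) = w(f_i) + d\eta_i. \]
We use the same symbols for the images of these forms in $C$. There is an isomorphism $\phi: K(C, c(\nabla)) \to K(C, w(f))$ that is the identity on $C$ and sends $y_i$ to $y_i + \eta_i$. Consider the chain
\begin{equation}\label{eqn:chain}
\begin{split}
\Omega(F) \longleftarrow K(A, c(\nabla)) &\to K(C, c(\nabla)) \\
&\stackrel{\phi}{\to} K(C, w(f)) \longleftarrow K(R_{[q]}, f) \stackrel{r}{\to} W_q.
\end{split}
\end{equation}
Both of the backward arrows are quasi-isomorphisms, so (\ref{eqn:chain}) is a weak morphism.

By (\ref{eqn:chevalley}), the characteristic map of $F$ factors through $K(A, c(\nabla))$. Following it along (\ref{eqn:chain}), we arrive at the morphism $\kappa_1: W_q \to K(C, w(f))$ given by
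\[ \kappa_1(c_i) = c_i(\nabla), \qquad \kappa_1(y_i) = y_i + \eta_i. \]
Let $\complex[s,ds]$ be the algebra of polynomial forms on the line, and define
\[ \kappa: W_q \to \complex[s,ds] \otimes K(C, w(f)) \]
by the formulas
\[ \kappa(c_i) = w(f_i) + d(s\eta_i), \qquad \kappa(y_i) = y_i + s\eta_i. \]
The elements $\kappa(c_i)$ lie in the subalgebra $\complex[s,ds] \otimes C$, which vanishes in degrees $\geq 2q+2$. Therefore $\kappa$ respects the relations of $S_{[q]}$. Since $d\kappa(y_i) = \kappa(c_i)$, it is a morphism of differential algebras.

The restriction of $\kappa$ to $s=1$ is $\kappa_1$, so $\kappa_1$ induces the same map in cohomology as the restriction $\kappa_0$ to $s=0$. But $\kappa_0$ is the composition
\[ W_q \to K(R_{[q]}, f) \to K(C, w(f)), \]
where the first arrow sends $c_i$ to $f_i$ and $y_i$ to $y_i$. The composition of that first arrow with $r$ is the identity of $W_q$. This proves the second statement.
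\end{proof}

\section{A large algebraic foliation}\label{sec:construction}

\subsection{The group and its weights}

Let $T \defequal (\complex^*)^q$ be the diagonal torus of $\GL_q(\complex)$, and let $G \subseteq \GL_q(\complex)$ be the semidirect product of $T$ with the group $\integers/q$ of cyclic permutation matrices. Let $\Lambda$ be the character lattice of $T$, and let $\sigma$ denote the action on $\Lambda$ of a generator of $\integers/q$. The algebra of invariant polynomials for $G$ is
\[ R \defequal \mathrm{S}(\Lambda \otimes \complex)^{\sigma} \cong H^\bullet(BG), \]
where $\Lambda$ is placed in degree $2$.

As a representation of $\integers/q$, the space $\Lambda \otimes \complex$ is the regular one. It therefore has a basis $\{x_a\}_{a \in \integers/q}$ such that $\sigma x_a = \zeta^a x_a$, where $\zeta = e^{2\pi i/q}$. The algebra $R$ has a basis consisting of those monomials $x_{a_1} \cdots x_{a_l}$ for which $a_1 + \dots + a_l \equiv 0 \pmod q$. We call $l$ the \emph{length} of the monomial. The invariant monomials
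\[ \mu_j \defequal x_1^{j-1} x_{1-j}, \qquad 1 \leq j \leq q, \]
will play a special role. Note that $\mu_j$ has length $j$ and that $\mu_q = x_1^q$.

Given $\alpha, \beta \in \Lambda$, we refer to the $2q$ characters $\sigma^g \alpha$ and $\sigma^g \beta$, for $g \in \integers/q$, as the \emph{weights}. Let $f_j \in R$ be their $j$th elementary symmetric function, and let $s_j \in R$ be the sum of their $j$th powers.

\begin{lemma}\label{lemma:weights}
There exist $\alpha, \beta \in \Lambda$ such that
\begin{enumerate}
\item any $q$ of the $2q$ weights are linearly independent, and
\item for $1 \leq j \leq q$, the coefficient of $\mu_j$ in $s_j$ is nonzero.
\end{enumerate}
\end{lemma}

\begin{proof}
The two conditions ask for the nonvanishing of finitely many polynomial functions of $(\alpha, \beta) \in (\Lambda \otimes \complex)^2$. Since $\Lambda^2$ is Zariski dense in this space, it is enough to check that none of the functions is identically zero.

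For (1), let $I, I' \subseteq \integers/q$ be subsets with $k$ and $q-k$ elements, respectively. We need the determinant of the vectors $\{\sigma^g \alpha\}_{g \in I}$ and $\{\sigma^g \beta\}_{g \in I'}$ to be nonzero for some $(\alpha,\beta)$. Take
\[ \alpha = x_0 + \dots + x_{k-1}, \qquad \beta = x_k + \dots + x_{q-1}. \]
The matrix is then block diagonal, with blocks $(\zeta^{ga})_{g \in I,\, 0 \leq a < k}$ and $(\zeta^{ga})_{g \in I',\, k \leq a < q}$. Up to nonzero factors in the rows, these are Vandermonde matrices with distinct nodes $\zeta^g$, so they are invertible.

For (2), take $\alpha = \sum_a x_a$ and $\beta = 0$. Then $s_j$ is $q$ times the invariant part of $(\sum_a x_a)^j$, in which every invariant monomial of length $j$ has a positive coefficient.
\end{proof}

From now on, we fix $\alpha$ and $\beta$ as in Lemma \ref{lemma:weights}.

\subsection{The retraction}

\begin{lemma}\label{lemma:retraction}
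There is a homomorphism of graded algebras $r: R_{[q]} \to S_{[q]}$ such that $r(f_i) = c_i$ for $1 \leq i \leq q$.
\end{lemma}

\begin{proof}
The variables are $x_1$ and the $x_{1-j}$ for $1 \leq j \leq q-1$. We define the \emph{height} $h$ of a monomial by setting
\[ h(x_1) = -1, \qquad h(x_{1-j}) = j-1 \quad (1 \leq j \leq q-1), \]
and extending additively. Since $h(x_a) \equiv -a \pmod q$, a monomial is invariant if and only if its height is divisible by $q$.

The algebra $R_{[q]}$ has a basis consisting of the invariant monomials of length $\leq q$. The height of such a monomial is at least $-q$, with equality only for $x_1^q = \mu_q$. Thus every basis element other than $\mu_q$ has nonnegative height. A monomial of height $0$ is determined by the exponents $n_j$ of the variables $x_{1-j}$, $1 \leq j \leq q-1$, and it is equal to $\mu_1^{n_1} \cdots \mu_{q-1}^{n_{q-1}}$.

Let $\mathfrak{n} \subseteq R_{[q]}$ be the span of the basis elements of positive height. The product of such an element with a monomial of nonnegative height again has positive height. Its product with $\mu_q$ has length greater than $q$ and so vanishes in $R_{[q]}$. Therefore $\mathfrak{n}$ is an ideal. By the previous paragraph, the quotient is the truncated polynomial algebra
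\[ R_{[q]}/\mathfrak{n} \cong \complex[\mu_1, \dots, \mu_q]_{[q]}, \qquad |\mu_j| = 2j. \]

Let $\psi: S_{[q]} \to R_{[q]}/\mathfrak{n}$ be the homomorphism that sends $c_i$ to the class of $f_i$. By Newton's identities, the image of $\psi$ contains the classes of $s_1, \dots, s_q$. By part (2) of Lemma \ref{lemma:weights}, the class of $s_j$ is a nonzero multiple of $\mu_j$ plus a polynomial in $\mu_1, \dots, \mu_{j-1}$. It follows by induction that the image contains every $\mu_j$. Thus $\psi$ is a surjection between spaces of the same finite dimension, so it is an isomorphism. We take $r$ to be the quotient map followed by $\psi^{-1}$.
\end{proof}

\subsection{The foliation}

Let $V = \complex^{2q}$ be the sum of the representations of $G$ induced from the characters $\alpha$ and $\beta$ of $T$. The torus acts on the coordinates of $V$ by the $2q$ weights, and $\integers/q$ permutes the coordinates. Let
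\[ U \defequal \{ v \in V : \mbox{at most $q$ coordinates of $v$ vanish} \}. \]
This is a $G$-invariant open set. At each of its points, at least $q$ coordinates are nonzero, so by part (1) of Lemma \ref{lemma:weights} the stabilizer in $T$ is finite. The $T$-orbits therefore form a $G$-invariant algebraic foliation of $U$ of codimension $q$. If $\mathfrak{t}$ denotes the Lie algebra of $T$, then the normal bundle of this foliation fits into the $G$-equivariant exact sequence
\begin{equation}\label{eqn:euler}
0 \to U \times \mathfrak{t} \to U \times V \to N_U \to 0.
\end{equation}

Let $E$ be the space of injective linear maps $\complex^q \to \complex^{2q}$. It is a principal $\GL_q(\complex)$-bundle over a Grassmannian, so $G$ acts on it freely and properly. We define
\[ X \defequal (U \times E)/G. \]
This is a connected, smooth algebraic variety. The products of $E$ with the $T$-orbits in $U$ form a foliation of $U \times E$ of codimension $q$. It is $G$-invariant, and the $G$-orbits are tangent to it, so it descends to an algebraic foliation of $X$ of codimension $q$.

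\begin{prop}\label{prop:large}
The foliation on $X$ is large.
\end{prop}

\begin{proof}
The complement of $U$ in $V$ is a union of linear subspaces of complex codimension $q+1$. The complement of $E$ in $\Hom(\complex^q, \complex^{2q})$ is a subvariety of the same codimension. Therefore $U \times E$ is $2q$-connected. It is the homotopy fibre of the map $X \to BG$ that classifies the principal bundle $U \times E \to X$, so this map induces an isomorphism in cohomology in degrees $\leq 2q$.

Reduce the structure group to a maximal compact subgroup of $G$, choose a connection, and let $w: R \to \Omega(X)$ be the Chern--Weil homomorphism, normalized so that characters correspond to first Chern classes. Then $w$ satisfies condition (1) of Definition \ref{dfn:universal}.

By (\ref{eqn:euler}), the normal bundle $N$ is the quotient of the bundle associated to $V$ by the bundle associated to $\mathfrak{t}$. The latter has finite structure group, since $T$ acts trivially on $\mathfrak{t}$, so its Chern classes vanish in complex cohomology. Therefore $c_i(N)$ is the $i$th Chern class of the bundle associated to $V$, which is represented by $w(f_i)$. This is condition (2), and condition (3) is Lemma \ref{lemma:retraction}.
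\end{proof}

\begin{ex}
Let $q=2$, let $t_1, t_2$ be the standard basis of $\Lambda$, and take the weights to be $t_1$, $t_2$, $2t_1+t_2$, and $t_1+2t_2$. With $x_0 = t_1+t_2$ and $x_1 = t_1-t_2$, we have
\[ s_1 = 4x_0, \qquad s_2 = 5x_0^2 + x_1^2, \]
so the conditions of Lemma \ref{lemma:weights} hold. In this case $R = \complex[x_0, x_1^2] = \complex[f_1,f_2]$, and the map $X \to BU(2)$ that classifies $N$ is an isomorphism in rational cohomology through degree $4$.
\end{ex}

\begin{rmk}
The leaf space of the foliation on $U$ is a toric orbifold of dimension $q$ in which every set of $q$ rays spans a cone. For $q \geq 2$, these cones overlap, and the leaf space is not Hausdorff. The manifold $X$ itself is Hausdorff.
\end{rmk}

\section{Independence of the secondary classes}\label{sec:main}

\subsection{Cohomology}

Let $F$ be the frame bundle of the normal bundle of the foliation on $X$. It is a connected, smooth algebraic variety that carries an algebraic foliation of codimension $q$ with a tautological framing.

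\begin{thm}\label{thm:injective}
The map $\Delta_F: H^\bullet(W_q) \to H^\bullet(F)$ is injective. Consequently, the universal map
\[ \Delta: H^\bullet(W_q) \to H^\bullet(\FG_q) \]
is injective for every $q$.
\end{thm}

\begin{proof}
By Propositions \ref{prop:large} and \ref{prop:criterion}, the map $\Delta_F$ has a left inverse. The second statement follows because $\Delta_F$ factors through $\Delta$.
\end{proof}

\subsection{Homotopy groups}

The left inverse in Proposition \ref{prop:criterion} comes from a weak morphism of algebras, and so it gives information about homotopy groups as well. We use the following facts from Sullivan's theory \cite{sullivan, fht}. A simply connected finite complex $Y$ has a minimal model $\mathcal{M}_Y$, which we take with complex coefficients. Its space of indecomposables in degree $n$ is $\Hom(\pi_n(Y), \complex)$, and the map that takes a cohomology class to the indecomposable part of a representative is dual to the Hurewicz map. For any weak morphism $\mathcal{M}_Y \rightsquigarrow B$, there is a morphism $\mathcal{M}_Y \to B$ that induces the same map in cohomology. Finally, the polynomial forms used in the theory are connected to the smooth forms on a manifold by a chain of quasi-isomorphisms.

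\begin{lemma}\label{lemma:spherical}
Let $M$ be a connected manifold with the homotopy type of a finite complex, and let $g: M \to Z$ be a map to a simply connected space. Let $H$ be a graded commutative algebra with $H^0 = \complex$, and let $\rho: H^\bullet(M) \to H$ be induced by a weak morphism $\Omega(M) \rightsquigarrow H$. If $b \in H^n(Z)$, $n>0$, is such that $\rho(g^*b) \notin H^{>0} \cdot H^{>0}$, then $b$ is nonzero on the Hurewicz image of $\pi_n(Z)$.
\end{lemma}

\begin{proof}
Replace $M$ by a finite complex, and attach finitely many $2$-cells to obtain a simply connected finite complex $Y$. Since $Z$ is simply connected, $g$ extends to a map $\tilde{g}: Y \to Z$. Restriction to $M$, followed by the given weak morphism, is a weak morphism $\mathcal{M}_Y \rightsquigarrow H$, which we replace by a morphism $\mathcal{M}_Y \to H$. This morphism takes a cocycle representing $\tilde{g}^*b$ to $\rho(g^*b)$, so the cocycle is not decomposable. Therefore $\tilde{g}^*b$ is nonzero on the Hurewicz image of $\pi_n(Y)$, and the result follows.
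\end{proof}

\begin{thm}\label{thm:spheres}
The following statements hold for every $q$.
\begin{enumerate}
\item For every nonzero $z \in H^n(W_q)$, $n>0$, there is a map $S^n \to \FG_q$ under which $\Delta(z)$ pulls back to a nonzero class.
\item For $1 \leq j \leq q$, there is a map $S^{2j} \to B\Gamma_q$ whose normal bundle has nonzero $j$th Chern class. Consequently, $\nu: B\Gamma_q \to B\GL_q(\complex)$ is surjective on rational homotopy groups.
\end{enumerate}
\end{thm}

\begin{proof}
The spaces $\FG_q$ and $B\Gamma_q$ are simply connected by Theorem \ref{thm:adachi}. The manifolds $F$ and $X$ are algebraic varieties, so they have the homotopy types of finite complexes.

By Proposition \ref{prop:criterion} and Corollary \ref{cor:vey}, there is a weak morphism $\Omega(F) \rightsquigarrow H^\bullet(W_q)$ that takes $\Delta_F(z)$ to $z$. Since all products of classes of positive degree vanish in $H^\bullet(W_q)$, the class $z$ is not decomposable. The first statement now follows from Lemma \ref{lemma:spherical}, applied to the classifying map $F \to \FG_q$.

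For the second statement, we apply Lemma \ref{lemma:spherical} to the classifying map $X \to B\Gamma_q$ and the weak morphism $\Omega(X) \rightsquigarrow S_{[q]}$ of Proposition \ref{prop:criterion}, noting that $c_j$ is not decomposable in $S_{[q]}$. The final assertion follows because the rational homotopy of $B\GL_q(\complex)$ consists of one copy of $\rationals$ in each of the degrees $2, 4, \dots, 2q$.
\end{proof}

By part (1) of Theorem \ref{thm:spheres}, we may choose, for each $n>0$, a set of $\dim H^n(W_q)$ elements of $\pi_n(\FG_q)$ whose pairings with $H^n(W_q)$ form a basis of the dual space. Together, they define a map $Y \to \FG_q$, where $Y$ is a finite wedge of spheres with one sphere for each of Vey's cocycles $y_I c_J$. The argument that follows is the one used by Hurder \cite{hurder:dual, hurder:rigid} for spherically supported classes, which now applies to all of them.

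\begin{cor}
The map $Y \to \FG_q$ is injective on rational homotopy groups. Thus the rational Whitehead algebra of $\FG_q$ contains a free graded Lie algebra with one generator for each of Vey's cocycles.
\end{cor}

\begin{proof}
The spheres have dimension at least $2q+1$, so $Y$ is simply connected. Suppose that $\gamma \in \pi_n(Y)$ becomes trivial in $\FG_q$, and extend the map over $Y' = Y \cup_\gamma e^{n+1}$. Replacing $Y'$ by a foliated manifold, we obtain a weak morphism from $W_q$ to the forms on $Y'$. By the choice of $Y$, its composition with the restriction to $Y$ induces an isomorphism in cohomology. It follows that there is a morphism $\mathcal{M}_Y \to \mathcal{M}_{Y'}$ whose composition with the restriction $\mathcal{M}_{Y'} \to \mathcal{M}_Y$ is a quasi-isomorphism, and hence an isomorphism. The restriction is therefore surjective on indecomposables. This means that $\pi_n(Y) \to \pi_n(Y')$ is rationally injective, so $\gamma$ is torsion.The second statement follows because the rational Whitehead algebra of a wedge of spheres is free \cite{fht}.
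\end{proof}

\section{Smooth foliations}\label{sec:smooth}

Let $\Gamma_q^{\reals}$ be the groupoid of germs of local diffeomorphisms of $\reals^q$. In this section, codimension means real codimension, and cohomology has real coefficients.

The construction of \S\ref{sec:construction} has no direct real analogue, since the real points of $U$ are only $(q-1)$-connected. However, a complex line bundle that is flat along the leaves of a smooth foliation of codimension $n$ may have $c_1^n \neq 0$. The standard example is the Poincar\'e bundle over the product of a torus with its dual. We will use this bundle to twist a plane in the normal directions.

\subsection{Examples in odd codimension}

\begin{prop}\label{prop:odd}
For every $k \geq 1$, there is a closed manifold $M_k$ with a foliation of codimension $2k+1$ whose normal bundle has total Pontryagin class $1+z$, where $z \in H^4(M_k)$ and $z^k \neq 0$.
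\end{prop}

\begin{proof}
Let $n = 2k-1$, let $\mathbb{T}^n = \reals^n/\integers^n$, and consider
\[ \widetilde{M} \defequal \reals^n \times \mathbb{T}^n \times S^3 \times S^{4k+1}, \]
where $S^3 \subseteq \complex^2$ and $S^{4k+1} \subseteq \complex^{2k+1}$ are the unit spheres. We let $a \in \integers^n$ and $\lambda \in U(1)$ act by
\begin{align*}
a \cdot (\theta, \xi, v_1, v_2, e) &= (\theta + a, \xi, e^{2\pi i \langle a, \xi \rangle} v_1, v_2, e), \\
\lambda \cdot (\theta, \xi, v_1, v_2, e) &= (\theta, \xi, \lambda v_1, \lambda^2 v_2, \lambda e).
\end{align*}
This is a free and proper action of $\integers^n \times U(1)$, and we let $M_k$ be the quotient.

The circle acts locally freely on $S^3$. The submanifolds $\reals^n \times \{\xi\} \times O \times S^{4k+1}$, where $O$ is an orbit in $S^3$, form a foliation of $\widetilde{M}$ of codimension $n+2 = 2k+1$. It is invariant under $\integers^n \times U(1)$, and the orbits of $U(1)$ are tangent to it, so it descends to $M_k$.

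Let $B = \mathbb{T}^n \times \mathbb{T}^n$. The coordinates $v_1$ and $v_2$ define complex line bundles $L_1$ and $L_2$ over $B \times \complex P^{2k}$, and $M_k$ is the unit sphere bundle of $L_1 \oplus L_2$. The Chern classes of these bundles are
\[ u \defequal c_1(L_1) = t + \omega, \qquad v \defequal c_1(L_2) = 2t, \]
where $t$ generates $H^2(\complex P^{2k})$ and $\omega = \pm \sum_i [d\theta_i \wedge d\xi_i] \in H^2(B)$. In particular, $\omega^{2k-1} \neq 0$ and $\omega^{2k} = 0$.

The normal bundle of the foliation is an extension of the trivial bundle tangent to the $\xi$ directions by the bundle normal to the orbits in $S^3$. The latter is obtained from $L_1 \oplus L_2$ by splitting off the radial and orbit directions, both of which are trivial. Therefore the total Pontryagin class is $(1+u^2)(1+v^2)$.

By the Gysin sequence, the kernel of $H^\bullet(B \times \complex P^{2k}) \to H^\bullet(M_k)$ is the ideal generated by $uv = 2t(t+\omega)$. Thus the total Pontryagin class is $1+z$, where $z = u^2+v^2$. On $M_k$, we have $u^2 = u\omega$ and $t^2 = -t\omega$, so
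\[ z^k = u^{2k} + v^{2k} = u\omega^{2k-1} - 4^k t\omega^{2k-1} = (1-4^k)\, t\,\omega^{2k-1}. \]
In degrees $\leq 4k$, the image of $H^\bullet(B \times \complex P^{2k})$ in $H^\bullet(M_k)$ agrees with the ring $H^\bullet(B)[t]/(t^2+t\omega)$, which is a free $H^\bullet(B)$-module with basis $\{1,t\}$. It follows that $z^k \neq 0$.
\end{proof}

For $k=1$, one can do better by using Thurston's theorem \cite{thurston} that the homotopy fibre of $B\Gamma_q^{\reals} \to BO(q)$ is $(q+1)$-connected. For $q=2$, it implies that $p_1$ is nonzero in $H^4(B\Gamma_2^{\reals})$. Since the normal bundle has rank $2$, its total Pontryagin class is $1+p_1$.

\subsection{Independence of Pontryagin monomials}

\begin{thm}\label{thm:pontryagin}
Let $\varphi$ be a nonzero real polynomial in $p_1, \dots, p_j$ that is homogeneous of degree $4m$. If
\[ q \geq 2m + \min(j, \lfloor m/2 \rfloor), \]
then $\varphi$ is nonzero in $H^{4m}(B\Gamma_q^{\reals})$.
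\end{thm}

\begin{proof}
Substitute for the $p_i$ the elementary symmetric functions of variables $z_1, \dots, z_j$. The result is a nonzero polynomial, so some monomial $z_1^{k_1} \cdots z_j^{k_j}$, with $\sum k_i = m$, occurs in it with a nonzero coefficient.

Let $Z_i$ be a point if $k_i = 0$, the space $B\Gamma_2^{\reals}$ if $k_i = 1$, and the manifold $M_{k_i}$ of Proposition \ref{prop:odd} if $k_i \geq 2$. In each case, $Z_i$ carries a Haefliger structure with total Pontryagin class $1+z_i$, and there is a class $a_i \in H_{4k_i}(Z_i)$ on which $z_i^{k_i}$ is nonzero. The product structure on $Z_1 \times \dots \times Z_j$ has total Pontryagin class $\prod (1+z_i)$. The value of $\varphi$ on $a_1 \times \dots \times a_j$ is therefore the chosen coefficient times $\prod \langle z_i^{k_i}, a_i \rangle$, which is nonzero.

The codimension of the product is $2m + \ell$, where $\ell$ is the number of indices with $k_i \geq 2$. Since $\ell \leq \min(j, \lfloor m/2 \rfloor)$, we may raise the codimension to $q$ by taking a further product with a Euclidean space foliated by points.
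\end{proof}

\begin{cor}
The map $H^\bullet(BO(q)) \to H^\bullet(B\Gamma_q^{\reals})$ is injective in degrees $\leq 8q/5$. Its restriction to $\reals[p_1, \dots, p_j]$ is injective in degrees $\leq 2q-2j$.
\end{cor}

\begin{proof}
If $4m \leq 8q/5$, then $2m + m/2 \leq q$. If $4m \leq 2q-2j$, then $2m + j \leq q$.
\end{proof}

\begin{rmk}
The loss of one codimension for each $k_i \geq 2$ is the only thing that separates Theorem \ref{thm:pontryagin} from the bound $2q$ in Bott's theorem. We have not been able to remove it, and the injectivity of $\Delta$ for smooth foliations is not decided by the methods of this paper.
\end{rmk}

\end{document}
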